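\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
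\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Universality of Coisotropic Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The higher derived brackets of a coisotropic submanifold form an $L_\infty$-algebra which is used to study its deformations. We prove that this deformation problem is universal, already in closed symplectic manifolds: every system of algebraic partial differential equations over $\Q$ on a torus occurs, both formally and smoothly. As a consequence, the formal and the actual moduli space can be prescribed independently. In particular, infinitesimal rigidity does not imply rigidity, and formally unobstructed deformations can be obstructed. The same holds for foliations and for actions of finitely presented groups on closed manifolds.
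\end{abstract}

\maketitle

\section{Introduction}

In \cite{OP} Oh and Park attached an $L_\infty$-algebra to every coisotropic submanifold $C$ of a symplectic manifold. Its underlying complex is the de~Rham complex along the characteristic foliation $\calF$. Cattaneo and Felder \cite{CF} obtained it from Voronov's higher derived brackets \cite{Vo}, and Cattaneo and Sch\"atz \cite{CS} proved that, in any Poisson manifold, these brackets do not depend on the tubular neighbourhood up to isomorphism.

One of the main purposes of this invariant is to describe the coisotropic submanifolds near $C$. In a general Poisson manifold it cannot do so, since it only sees the jet of the Poisson structure along $C$. In the symplectic case there is no such loss. The Maurer--Cartan equation is exactly the condition of being coisotropic \cite{OP,SZ1}, and gauge equivalence is exactly Hamiltonian isotopy \cite{SZ2}. It is known that there are obstructions \cite{Za,OP}. Two basic questions remain. Which moduli spaces occur? And what do the cohomology and the formal deformation theory of the $L_\infty$-algebra say about them?

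Our main result is that the problem contains every system of algebraic partial differential equations with rational coefficients on a torus. Given such a system and a solution $u^0$, we construct a closed coisotropic submanifold $C$ of a closed symplectic manifold such that $i)$ the formal deformations of $C$ are the formal deformations of $u^0$ (Theorem~\ref{formal}) and $ii)$ the local moduli space of $C$ is the space of smooth solutions near $u^0$ (Theorem~\ref{smooth}). If $u^0$ is real-analytic, so is $C$.

It follows that the formal and the actual moduli space are unrelated in general: they can be any two germs of real algebraic varieties defined over $\Q$ (Theorem~\ref{independent}). For instance, there is a real-analytic $C$ with $H^1(\calF)=0$ which has a nontrivial smooth deformation. There is also a rigid real-analytic $C$ whose formal moduli space is a smooth line.

The construction applies to group actions and foliations as well (subsection~\ref{s:actions}). Weil \cite{We} proved that a homomorphism from a finitely generated group $\Gamma$ to a Lie group is locally rigid if $H^1(\Gamma,\frg)=0$. Zimmer \cite{Zi} studied the corresponding condition $H^1(\Gamma,\Vect(S))=0$ for actions on a closed manifold $S$. Fisher \cite{Fi} deduced local rigidity from it under an additional tameness hypothesis, as Hamilton \cite{Ha} had done for foliations. To our knowledge it was open whether the vanishing of the cohomology suffices. We show that it does not, in either case.

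Universality theorems for finite-dimensional moduli spaces are due to Mn\"ev \cite{Mn}, Kapovich and Millson \cite{KM} and Vakil \cite{Va}. From \cite{KM} we take the idea of writing equations as relations in a group. In our setting the group acts on a symplectic manifold and the unknowns are functions. The local rigidity theorems of Fisher and Margulis \cite{FM1,FM2} allow us to hold a part of the action fixed.

\section{Deformation problems}

We describe the three deformation problems to be compared: those of coisotropic submanifolds, of solutions of equations, and of group actions.

\subsection{Preliminaries}

All spaces of smooth objects carry the $C^\infty$ topology, and $\T:=\R/2\pi\Z$. A test algebra is a finite-dimensional commutative local algebra $A=\R\oplus\frm$.

Most arguments are carried out in two settings at once. In the \emph{formal setting}, a small deformation of an object is an object over a test algebra which reduces to the given one modulo $\frm$. In the \emph{smooth setting} it is a nearby object. There, an assertion that small data yield a small result means that the result lies in any prescribed neighbourhood once the data lie in a suitable one. A small element of a Lie group with Lie algebra $\frg$ is a small deformation of the identity. In the formal setting this is an element of $\exp(\frg\otimes\frm)$.

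Let $C$ be a closed coisotropic submanifold of a symplectic manifold $M$, with characteristic foliation $\calF$. After the choice of a tubular neighbourhood, the higher derived brackets of the Poisson bivector field turn $\Omega_\calF=\Gamma(\Lambda\calF^*)\cong\Gamma(\Lambda NC)$ into an $L_\infty$-algebra. We suppress the degree shift. Let $\Def_C(A)$ be the set of Maurer--Cartan elements in $\Omega^1_\calF\otimes\frm$ modulo gauge equivalence. By \cite[Section~4]{CS}, the functor $\Def_C$ can be computed with any tubular neighbourhood. Its tangent space is $\Def_C(\R[\epsilon]/\epsilon^2)=H^1(\calF)$.

Submanifolds near $C$ are graphs of elements of $\Omega^1_\calF$. Following \cite{SZ2}, we call two coisotropic graphs \emph{equivalent} if a Hamiltonian isotopy moves one to the other through graphs. We call $C$ \emph{rigid} if all coisotropic submanifolds sufficiently near $C$ are equivalent to $C$.

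\subsection{Differential and functional systems}

\begin{Definition}
A \textsf{differential system} is a finite set of equations for a map $u\in C^\infty(\T^d,\R^r)$, each of which is a polynomial with rational coefficients in the functions $\cos x_k$, $\sin x_k$, the components of $u$ and their partial derivatives.
\end{Definition}

\begin{Definition}
A \textsf{functional system} is a finite set of equations for maps $\varphi_1,\dots,\varphi_r\in C^\infty(\T^n,\mathrm U(1))$, each of one of the forms
\begin{align}
\varphi_j&=\varphi_l\circ L, && L\in\SL_n(\Z),\label{F1}\\
R(\varphi_1,\dots,\varphi_r)&=0, && R\text{ a Laurent polynomial over }\Q(i).\label{F2}
\end{align}
\end{Definition}

A system of either kind is \emph{pointed} if a solution has been chosen. We write $\Sol$ for the space of solutions and $\Sol(A)$ for the set of formal deformations of the chosen one. These are the solutions of the form $u^0+a$, respectively $\varphi^0e^{ia}$, with $a$ a smooth map to $\R^r\otimes\frm$. An \emph{equivalence} of pointed systems consists of natural bijections between the sets $\Sol(A)$ and a homeomorphism between the germs of $\Sol$ at the base points. We require that smooth paths correspond to smooth paths, and that their velocities correspond under the bijection for $A=\R[\epsilon]/\epsilon^2$.

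\begin{Lemma}\label{reduction}
Every pointed differential system is equivalent to a pointed functional system with $n\ge7$ in which $\varphi_1=e^{ix_1}$ for all solutions near the base point. If $u^0$ is real-analytic, so is $\varphi^0$.
\end{Lemma}

This elementary Lemma is proved in the Appendix.

\begin{Example}\label{integrals}
Differential systems can contain complex-valued unknowns, unknown constants, and unknowns depending on some of the variables only. They can also contain mean values. Indeed, let $h$ be one of the variables, and consider
\[
\partial_hw=f-v,\qquad w=v_1\sin h+w_1(1-\cos h),\qquad \partial_hv=\partial_hv_1=0 .
\]
These equations say that $v$ is the mean of $f$ over $h$ and that $w$ is the primitive of $f-v$ vanishing at $h=0$. For each $f$ they have exactly one solution $(v,w,v_1,w_1)$. It depends linearly and continuously on $f$, and it is real-analytic if $f$ is.
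\end{Example}

\subsection{Suspensions}\label{s:susp}

Let $S$ be a closed connected symplectic manifold and $(P,\alpha)\to S$ a prequantum circle bundle. The group $\calG$ of diffeomorphisms of $P$ preserving $\alpha$ is a Fr\'echet Lie group \cite{RS}. It acts on $S$, and the kernel of this action is the central circle. The map $X\mapsto\alpha(X)$ identifies its Lie algebra with $\frg=C^\infty(S)$. We fix signs so that the Lie bracket is the Poisson bracket.

Let $\Gamma$ be a finitely presented group and $\rho\colon\Gamma\to\calG$ a homomorphism. We denote by $\Def_\rho(A)$ the set of lifts of $\rho$ to homomorphisms $\Gamma\to\exp(\frg\otimes\frm)\rtimes\calG$, modulo conjugation by $\exp(\frg\otimes\frm)$.

By a theorem of Gompf \cite{Go}, $\Gamma$ is the fundamental group of a closed symplectic $4$-manifold $B$. Let $\tilde B$ be its universal cover and let $\bar B$ be $B$ with the opposite symplectic form. Then
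\[
M:=\bar B\times(\tilde B\times_\Gamma S)
\]
is a closed symplectic manifold and a flat $S$-bundle over $\bar B\times B$. The part of $M$ over the diagonal is a coisotropic submanifold $C\cong\tilde B\times_\Gamma S$ of codimension $4$, which we call the \emph{suspension} of $\rho$. We may take $B$ and its symplectic form real-analytic \cite{KL}. So $M$, its symplectic form and $C$ are real-analytic if $S$, its symplectic form and the action are.

By Weinstein's Lagrangian neighbourhood theorem, a neighbourhood of $C$ is symplectomorphic to a neighbourhood of the zero section in $T^*\tilde B\times_\Gamma S$. We always use this tubular neighbourhood. The next statement is the usual correspondence between flat connections and representations; compare \cite{GM}.

\begin{Proposition}\label{dictionary}
The $L_\infty$-algebra of $C$ is the differential graded Lie algebra $\Omega(\tilde B,\frg)^\Gamma$, and the coisotropic graphs are the graphs of flat connections. Moreover:
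\begin{enumerate}
\item Holonomy gives natural bijections $\Def_C(A)\cong\Def_\rho(A)$.
\item The holonomy map $\hol$ from coisotropic graphs to $\Hom(\Gamma,\calG)$ is continuous. Near $\rho$ it has a continuous right inverse sending $\rho$ to $C$. Both maps preserve smooth paths.
\item Small coisotropic graphs whose holonomies are conjugate by a small element of $\calG$ are equivalent.
\item Regard the characteristic foliations of two coisotropic graphs as foliations of $C$. If a diffeomorphism homotopic to the identity maps one to the other, then the two holonomy actions on $S$ are conjugate in $\Diff(S)$. This applies in particular to equivalent graphs.
\end{enumerate}
\end{Proposition}

\begin{proof}
Use canonical coordinates $(b,p)$ on $T^*\tilde B$ with $\{p_j,f\}=-\partial f/\partial b_j$. The Poisson bivector field is the sum of the canonical one and that of $S$, and its coefficients do not depend on $p$. Hence the first derived bracket is the de~Rham differential of $\tilde B$, the second is induced by the bracket of $\frg$, and the others vanish. The graph of $\eta=\sum\eta_j\,\dd b_j$ is cut out by the functions $p_j-\eta_j$, and
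\[
\{p_j-\eta_j,p_l-\eta_l\}=\partial_j\eta_l-\partial_l\eta_j+\{\eta_j,\eta_l\}.
\]
So it is coisotropic if and only if $\dd\eta+\frac12[\eta,\eta]=0$.

Fix $b_0\in\tilde B$. In either setting a flat $\eta$ equals $F^{-1}\dd F$ for a unique group-valued map $F$ on $\tilde B$ with $F(b_0)=1$. The holonomy $\rho'$ is defined by
\begin{equation}\label{developing}
F(\gamma b)=\rho'(\gamma)F(b)\rho(\gamma)^{-1}.
\end{equation}
In the smooth setting $F$ is obtained by integrating vector fields on the closed manifold $P$, so $\hol$ is continuous and preserves smooth paths.

Conversely, let $\rho'$ be a small deformation of $\rho$. Maps satisfying \eqref{developing} are sections of a flat bundle over $B$. Trivialize it over finitely many discs by choosing lifts of the discs to $\tilde B$. On overlaps, the constant local sections $1$ differ by finitely many small elements $\rho'(\gamma)\rho(\gamma)^{-1}$. Starting with a disc around $b_0$, we patch these sections one after the other, using fixed cut-off functions and a chart at the identity of the group. The result $F$ gives a small flat connection with holonomy $\rho'$, which depends smoothly on $\rho'$ and vanishes for $\rho'=\rho$. This proves (2) and the surjectivity in (1).

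Gauge equivalent connections have conjugate holonomies. Suppose conversely that $\eta,\eta'$ are small and $\hol\eta'=g(\hol\eta)g^{-1}$ with $g$ small. Then $k=F^{-1}g^{-1}F'$ is a small gauge transformation with $\eta'=k^{-1}\eta k+k^{-1}\dd k$. This proves (1). In the smooth setting we join $1$ to $k$ over each disc by a segment in the chart, and patch as before to get a small path $k_t$ of gauge transformations. Put $h_t=k_t^{-1}\dot k_t\in C^\infty(C)$. The Hamiltonian flow of the pullback of $h_t$ moves graphs according to $\dot\eta_t=\dd h_t+[\eta_t,h_t]$, so it moves $\eta$ to $\eta'$. Cutting off the Hamiltonian away from these graphs gives (3).

On the cover $\tilde B\times S$ of $C$, the characteristic leaves of the graph of $\eta$ are the fibres of $(b,s)\mapsto F(b)s$. By \eqref{developing}, $\Gamma$ acts on the leaf space $S$ through the holonomy. A diffeomorphism homotopic to the identity has a $\Gamma$-equivariant lift to this cover. Passing to leaf spaces gives (4).
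\end{proof}

\section{Universality}

To every pointed differential system, with base point $u^0$, we shall associate a closed coisotropic submanifold $C$ of codimension $4$ in a closed symplectic manifold. All these data are real-analytic if $u^0$ is. The submanifold has the following two properties.

\begin{Theorem}\label{formal}
There are bijections $\Def_C(A)\cong\Sol(A)$, natural in the test algebra $A$. In particular, $H^1(\calF)$ is isomorphic to the space of solutions of the system linearized at $u^0$.
\end{Theorem}

\begin{Theorem}\label{smooth}
There are a neighbourhood $\calU$ of $u^0$ in $\Sol$, a neighbourhood $\calV$ of $C$ in the space of coisotropic submanifolds, and continuous maps
\[
\calU\to\calV,\quad u\mapsto C_u,\qquad\qquad\kappa\colon\calV\to\calU,
\]
with $C_{u^0}=C$ and $\kappa(C_u)=u$, such that:
\begin{enumerate}
\item Two elements of $\calV$ are equivalent if and only if they have the same image under $\kappa$. Hence the local moduli space $\calV/{\sim}$ is homeomorphic to $\calU$.
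\item Both maps preserve germs of smooth paths at the base points. The class in $H^1(\calF)$ of the velocity of a path $C_t$ corresponds, under Theorem~\ref{formal}, to the velocity of $\kappa(C_t)$.
\item For each $u\in\calU$ there are only countably many $u'\in\calU$ such that the characteristic foliations of $C_u$ and $C_{u'}$ are diffeomorphic.
\end{enumerate}
\end{Theorem}

By Lemma~\ref{reduction} we may start from a pointed functional system on $\T^n$. The submanifold $C$ will be a suspension. The group $\Gamma$ will be generated by a subgroup $\Gamma_0$, whose action cannot be deformed, and by one further element for each unknown.

\subsection{The symplectic fibre}

Fix $N\ge6$ larger than the number of monomials in each of the equations \eqref{F2}. Let
\[
S:=\T^{2n}\times\CC P^{N-1},\qquad P:=(\R^n\times\R^n\times S^{2N-1})/\Z^{2n},
\]
where $(a,b)\in\Z^{2n}$ acts by $(x,y,w)\mapsto(x+2\pi a,\,y+2\pi b,\,e^{2ib\cdot x}w)$. With $\langle v,w\rangle=\sum v_j\bar w_j$, the form
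\[
\alpha=\Imag\langle\dd w,w\rangle-\tfrac1\pi\,y\cdot\dd x
\]
descends to $P$ and makes it a prequantum bundle over $S$. We put $\mu_j:=|w_j|^2$. We need two subgroups of $\calG$.

The first is $\Symp_{2n}(\Z)$. In terms of $w'=e^{-ix\cdot y/2\pi}w$ we have
\[
\alpha=\Imag\langle\dd w',w'\rangle+\tfrac1{2\pi}(x\cdot\dd y-y\cdot\dd x),
\]
and $(a,b)$ multiplies $w'$ by $e^{i(b\cdot x-a\cdot y)}$. So the linear action on $(x,y)$, with $w'$ fixed, descends to $P$ and preserves $\alpha$. We shall use the elements
\[
\Theta(x,y)=(x,y+x),\qquad\hat L(x,y)=(Lx,(L^t)^{-1}y)\quad\text{for }L\in\SL_n(\Z).
\]

The second is $C^\infty(\T^n,\SU(N))$. An element $k$ acts by
\[
(x,y,w)\mapsto(x,\,y+\pi\xi,\,k(x)w),\qquad\xi_j=\Imag\langle k^{-1}\partial_jk\,w,w\rangle .
\]
The shift of $y$ is the only one for which $\alpha$ is preserved, so this is an action. It is faithful, and so is the action of its Lie algebra. Constant maps commute with $\Symp_{2n}(\Z)$, and for all $k$
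\begin{equation}\label{conj}
\Theta k=k\Theta,\qquad\hat L^{-1}k\hat L=k\circ L .
\end{equation}
For $\varphi\in C^\infty(\T^n,\mathrm U(1))$ we set
\[
E(\varphi):=\diag(\varphi,\varphi^{-1},1,\dots,1)\in\calG .
\]
Evaluating $\alpha$ on the generating vector field gives $E(e^{ia})=\exp\bigl(a(x)(\mu_1-\mu_2)\bigr)$.

\subsection{A rigid subgroup}

For a positive multiple $q$ of $5$, let $\Lambda\subset\SU(N)$ be the group of matrices with entries in $\Z[i,1/q]$. It is a cocompact lattice in the product of the corresponding $p$-adic groups, $p\mid q$. These have rank at least $2$ because $N\ge6$. Hence $\Lambda$ is finitely presented and has Kazhdan's property (T), as does $\Symp_{2n}(\Z)$; see \cite{Ma}.

The number $\zeta=(3+4i)/5$ is not a root of unity. In each coordinate plane, $\Lambda$ contains $\diag(\zeta,\zeta^{-1})$ and the real rotation through the angle $\arg\zeta$. So every subgroup $\mathrm S(\mathrm U(N_1)\times\dots\times\mathrm U(N_l))$ defined by a partition of the coordinates has a dense subgroup generated by finitely many elements of $\Lambda$. We call these groups \emph{block subgroups}. In particular $\Lambda$ is dense in $\SU(N)$. Put
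\[
\Gamma_0:=\Symp_{2n}(\Z)\times\Lambda\to\calG .
\]

We use the following cases of the main theorems of \cite{FM1} and \cite{FM2}.

\begin{Theorem}[Fisher--Margulis]\label{FM}
Consider either an isometric action of a discrete group with property~\textup{(T)} on a closed Riemannian manifold, or an action of $\SL_n(\Z)$, $n\ge3$, or of $\Symp_{2n}(\Z)$, $n\ge2$, by automorphisms of a torus. Then every $C^\infty$-small perturbation of the action is conjugate to it by a $C^\infty$-small diffeomorphism.
\end{Theorem}

We also need two standard facts about a hyperbolic automorphism $\gamma$ of a torus.
\begin{itemize}
\item[(a)] A smooth $\gamma$-invariant tensor field has constant coefficients.
\item[(b)] If $f\in L^2$ and $f\circ\gamma-f$ is smooth, then $f$ is smooth.
\end{itemize}
Indeed, there are $c>0$ and $\theta>1$ such that the orbit $(\nu_j)$ of any frequency $\nu\ne0$ satisfies $|\nu_j|\ge c\,\theta^{|j|}|\nu|$ on at least one of its two halves. Along this half, the Fourier coefficients of an invariant tensor decay at most exponentially unless they vanish. Smoothness therefore gives (a). In (b), $\hat f(\nu)$ is, up to sign, the sum of the Fourier coefficients of $f\circ\gamma-f$ along this half, so it decreases rapidly in $\nu$.

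\begin{Lemma}\label{centralizer}
A diffeomorphism of $S$ commuting with $\Lambda$ has the form $\psi_0\times\id$. If it commutes with $\Gamma_0$, then $\psi_0=\pm\id$. Smooth $\Gamma_0$-invariant functions on $S$ are constant, and $\Gamma_0$-invariant $2$-forms are parallel.
\end{Lemma}

\begin{proof}
By density the diffeomorphism commutes with $\SU(N)$. This group is transitive on $\CC P^{N-1}$, and the stabilizer of a point fixes no other point. The first claim follows. If $\psi_0$ commutes with $\Symp_{2n}(\Z)$, its Jacobian matrix is constant by (a), and hence equals $\pm1$. Also $\psi_0(0)=0$, since $0$ is the only common fixed point of $\Symp_{2n}(\Z)$. An $\SU(N)$-invariant function is a function on $\T^{2n}$. An $\SU(N)$-invariant $2$-form is the sum of a $2$-form on $\T^{2n}$ and of the Fubini--Study form multiplied by a function on $\T^{2n}$. So the last claims follow from (a).
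\end{proof}

\begin{Lemma}\label{frame}
In both settings, every small deformation of $\Gamma_0\to\calG$ is conjugate to the original homomorphism by a small element. For a germ of a smooth path of deformations, the conjugating element can be chosen to depend smoothly on the parameter.
\end{Lemma}

\begin{proof}
In the formal setting it suffices, by induction on the powers of $\frm$, to prove that $H^1(\Gamma_0,\frg)=0$. We first argue as in \cite{LZ}. The group $\Lambda$ acts unitarily on each Sobolev space of $S$. By property (T), a cocycle $\Lambda\to\frg$ is a coboundary in each of them. The primitive is unique if we require its $\SU(N)$-average to vanish, so it is smooth. Thus $H^1(\Lambda,\frg)=0$, and therefore
\[
H^1(\Gamma_0,\frg)=H^1(\Symp_{2n}(\Z),\frg^\Lambda)=H^1(\Symp_{2n}(\Z),C^\infty(\T^{2n})).
\]
A cocycle on the right has a primitive in $L^2$ by property (T), and this primitive is smooth by (b).

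Now let $\rho'$ be a small deformation in the smooth setting, and consider the induced action on $S$. By Theorem~\ref{FM}, after conjugation by a small diffeomorphism $\Lambda$ acts in the standard way. By Lemma~\ref{centralizer}, $\Symp_{2n}(\Z)$ then acts on the factor $\T^{2n}$ only, and Theorem~\ref{FM} applies again. We obtain a small $\psi\in\Diff(S)$ such that $\psi^{-1}\rho'(\gamma)\psi=\gamma$ on $S$ for all $\gamma\in\Gamma_0$.

Let $\omega$ be the symplectic form of $S$. The form $\psi^*\omega$ is $\Gamma_0$-invariant, hence parallel. It is also cohomologous to $\omega$, so $\psi^*\omega=\omega$. Parallel transport along short geodesics lifts $\psi$ to a small bundle automorphism $\tilde\psi$ of $P$. Then $\tilde\psi^*\alpha=\alpha+\beta$, where $\beta$ is a small closed $1$-form on $S$.

Take $\gamma=-1\in\Symp_{2n}(\Z)$. The map $\tilde\psi^{-1}\rho'(\gamma)\tilde\psi$ preserves $\alpha+\beta$, and it differs from $\gamma$ by a rotation of the fibres through a small function. Hence $\gamma^*\beta-\beta$ is exact. Since $\gamma$ acts as $-1$ on $H^1(S,\R)$, the form $\beta$ is exact. Correcting $\tilde\psi$ by a small primitive of $\beta$, we get a small lift $g\in\calG$ of $\psi$. Now $g^{-1}\rho'g$ differs from the original homomorphism by a small character of $\Gamma_0$. This character is trivial because $\Gamma_0$ has finite abelianization.

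Finally, let $\rho'_t$ be a smooth path of deformations. For small $\epsilon$, the family $\rho'_{\epsilon\sin s}$, $s\in\T$, defines a small perturbation of the standard action on $S\times\T$, in which $\Gamma_0$ acts trivially on $\T$. The two applications of Theorem~\ref{FM} remain valid with $\T^{2n+1}$ in place of $\T^{2n}$, and give a small conjugating diffeomorphism $\Psi$. The function $s\circ\Psi$ is invariant under the standard action, so it depends on $s$ alone. After composing with a diffeomorphism of $\T$ we may therefore assume that $\Psi$ preserves $s$. This gives a smooth family $\psi_t$, and the construction of $g$ from $\psi$ preserves smoothness.
\end{proof}

\subsection{Unknown functions as group elements}

Let $T\subset\SU(N)$ be the diagonal torus. Let $\frg_T\subset\frg$ be the space of functions which are $T$-invariant and independent of $y$, i.e., which depend only on $x$ and $\mu$. It is an abelian subalgebra, so $\exp\colon\frg_T\to\calG$ is a homomorphism. It is injective on small elements, because a $C^1$-small vector field has no nonconstant orbits of period one. Its image commutes with $C^\infty(\T^n,T)$, since this group preserves $x$ and $\mu$.

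\begin{Lemma}\label{log}
Let $H$ be a block subgroup. In both settings, a small element $g$ commuting with $\Theta$ and $H$ equals $\exp h$ for a small $H$-invariant function $h$ of $x$ and $\mu$.
\end{Lemma}

\begin{proof}
For a dense set of $x$ the translation by $x$ is minimal on $\T^n$. So a continuous $\Theta$-invariant map defined on $S$ is independent of $y$. In the formal setting we apply this to $h=\log g$, and we are done.

In the smooth setting write the map induced by $g$ on $S$ as $(x+\xi,\,y+\upsilon,\,W)$, with small functions $\xi,\upsilon\colon S\to\R^n$. Commutation with $\Theta$ says that $\xi$ and $W$ are $\Theta$-invariant and that $\upsilon\circ\Theta-\upsilon=\xi$. Integrating the last equation over $y$ gives $\xi=0$. So $\upsilon$ is $\Theta$-invariant too. Hence the induced map commutes with the compact group $K=\T^n\times H$, where $\T^n$ translates $y$.

Choose a $K$-equivariant Weinstein neighbourhood of the diagonal in $\bar S\times S$. It identifies small symplectomorphisms with small closed $1$-forms, and short Hamiltonian isotopies with paths of exact forms \cite[Chapters 9 and 10]{MS}. The form $\beta$ corresponding to $g$ is $K$-invariant. It is exact, because $g$ is joined to $1$ by a short path in $\calG$. So the forms $t\beta$ define a Hamiltonian isotopy commuting with $K$. Its Hamiltonians $h_t$, normalized to have mean zero, are small and $K$-invariant, and therefore commute with each other. Thus $g=\exp h$, where $h$ is the sum of $\int_0^1h_t\,\dd t$ and a small constant.
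\end{proof}

Let $H_1$ and $H_2$ be the block subgroups of the partitions
\[
\{1\},\{2\},\{3,\dots,N\}\qquad\text{and}\qquad\{1,3\},\{2,4\},\{5,\dots,N\}.
\]
Let $\sigma\in\Lambda$ be the rotation through $\pi/2$ in the first two coordinates, and let $\tau\in\Lambda$ be the permutation matrix of $(13)(24)$. Consider the following conditions on an element $g$:
\begin{itemize}
\item[(R1)] $g$ commutes with $\Theta$ and with $H_1$;
\item[(R2)] $g\,\tau g\tau^{-1}$ commutes with $H_2$;
\item[(R3)] $g\,\sigma g\sigma^{-1}=1$.
\end{itemize}
By density they amount to finitely many relations between $g$ and elements of $\Gamma_0$. They are satisfied by every $E(\varphi)$.

\begin{Lemma}\label{unknown}
In both settings, a small deformation of $E(\varphi)$ satisfying \textup{(R1)--(R3)} equals $E(\varphi e^{ia})$ for a unique small real function $a$ on $\T^n$.
\end{Lemma}

\begin{proof}
By (R1) and Lemma~\ref{log}, the deformation is $E(\varphi)\exp h$ with $h=h(x,\mu_1,\mu_2)$ small. By (R2), $\exp(h+h\circ\tau)$ commutes with $H_2$. Lemma~\ref{log} and the injectivity of $\exp$ then show that
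\[
h(x,\mu_1,\mu_2)+h(x,\mu_3,\mu_4)
\]
depends only on $x$, $\mu_1+\mu_3$ and $\mu_2+\mu_4$. Here $\mu_1,\dots,\mu_4$ can be any positive numbers with sum less than $1$. So the $\mu$-gradient of $h$ takes the same value at $(\mu_1,\mu_2)$ and at $(\mu_3,\mu_4)$. Any two interior points of the triangle can be compared in this way with a third point near the origin. Hence $h=a(x)\mu_1+b(x)\mu_2+c(x)$. Now (R3) gives $h(x,\mu_1,\mu_2)+h(x,\mu_2,\mu_1)=0$, that is, $b=-a$ and $c=0$. The function $a=h(\cdot,1,0)$ is smooth and small, and $\exp h=E(e^{ia})$.
\end{proof}

\subsection{Equations as relations}

Put $g_j=E(\varphi_j)$ for $j=1,\dots,r$. By \eqref{conj}, equation \eqref{F1} is equivalent to
\begin{itemize}
\item[(R4)] $g_j=\hat L^{-1}g_l\hat L$.
\end{itemize}

Next consider an equation \eqref{F2}, written as $\sum_{j=1}^mc_j\varphi^{\nu_j}=0$ with $\nu_j\in\Z^r$, $c_j\ne0$ and $m<N$. The element
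\[
D=\diag\bigl(\varphi^{\nu_1},\dots,\varphi^{\nu_m},\varphi^{-\nu_1-\dots-\nu_m},1,\dots,1\bigr)
\]
is a product of conjugates of the $g_l^{\pm1}$ by signed permutation matrices in $\Lambda$. We fix such an expression and regard $D$ as a word. For a nonzero $v\in\CC^m$ let $s_v\in\SU(N)$ act on $\CC^m$ as the unitary reflection with $s_vv=-v$, on the next coordinate as $-1$, and trivially on the remaining ones. Put $c=(c_1,\dots,c_m)$ and $e=(1,\dots,1)$. The matrices $s_c$ and $s_e$ have entries in $\Q(i)$. We now choose $q$ so that they lie in $\Lambda$ for all equations of the system. Consider the relation
\begin{itemize}
\item[(R5)] $Ds_cD^{-1}$ commutes with $s_e$.
\end{itemize}

\begin{Lemma}\label{equation}
Equation \eqref{F2} implies \textup{(R5)}. For small deformations of a solution of \eqref{F2}, the two are equivalent in both settings.
\end{Lemma}

\begin{proof}
Let $v=Dc/|c|$ and $v'=e/|e|$, and let $\Pi,\Pi'$ be the orthogonal projections onto these unit vectors. Since $Ds_cD^{-1}=s_v$, relation (R5) says that $[\Pi,\Pi']=0$. Equation \eqref{F2} says that $\delta:=\langle v',v\rangle$ vanishes, and this implies (R5). Conversely, $[\Pi,\Pi']v'=\delta\,(v-\bar\delta v')$. Taking the scalar product with $v$, we see that (R5) implies $\delta(1-\delta\bar\delta)=0$. For small $\delta$ this forces $\delta=0$.
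\end{proof}

Let $\Gamma$ be the quotient of the free product of $\Gamma_0$ and the free group on $g_1,\dots,g_r$ by the relations (R1)--(R3) for each $g_j$, and by the relation (R4) or (R5) for each equation. It is finitely presented. Every solution $\varphi$ of the functional system defines a homomorphism
\[
\rho_\varphi\colon\Gamma\to\calG,\qquad g_j\mapsto E(\varphi_j),
\]
which is the standard one on $\Gamma_0$.

\begin{Proposition}\label{group}
Let $\varphi$ be any solution.
\begin{enumerate}
\item In both settings, every small deformation of $\rho_\varphi$ is conjugate by a small element to $\rho_{\varphi'}$, where $\varphi'$ is a solution and a small deformation of $\varphi$. For a germ of a smooth path of deformations, $\varphi'$ and the conjugating element can be chosen to depend smoothly on the parameter.
\item In the formal setting, $\varphi'$ is unique.
\item If $\varphi,\varphi'$ are solutions with $\varphi_1=\varphi'_1=e^{ix_1}$ whose actions on $S$ are conjugate in $\Diff(S)$, then $\varphi=\varphi'$.
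\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma~\ref{frame} we may assume that the deformation is standard on $\Gamma_0$. By Lemma~\ref{unknown} it sends $g_j$ to some $E(\varphi'_j)$. By (R4) and Lemma~\ref{equation}, $\varphi'$ is a solution. One reads off $\varphi'_j$ from the action of $g_j$ on $\CC P^{N-1}$, so it is smooth in any parameter. This proves (1).

A conjugation between two homomorphisms of the form $\rho_{\varphi'}$ commutes with $\Gamma_0$. We apply Lemma~\ref{centralizer}. In (2), the conjugating element is the exponential of a constant, hence central. In (3), it is $\pm\id\times\id$, so $\varphi'(x)=\varphi(\pm x)$, and the first component excludes the minus sign.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{formal} and~\ref{smooth}]
Let $C$ be the suspension of $\rho=\rho_{\varphi^0}$. It is real-analytic if $\varphi^0$ is. Propositions~\ref{dictionary} and~\ref{group} give $\Def_C(A)\cong\Def_\rho(A)\cong\Sol(A)$, which is Theorem~\ref{formal}.

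We identify solutions $u$ near $u^0$ with solutions $\varphi$ near $\varphi^0$. Let $C_u$ be the image of $\rho_\varphi$ under the right inverse of $\hol$. For $C'$ in a small neighbourhood $\calV_0$ of $C$, let $\kappa(C')$ be the solution which Proposition~\ref{group}(1) assigns to $\hol C'$. By Proposition~\ref{group}(3) it is well defined, and $\kappa(C_u)=u$.

To see that $\kappa$ is continuous, let $C'_j\to C'$ and $g^{-1}(\hol C')g=\rho_\varphi$. Then $g^{-1}(\hol C'_j)g\to\rho_\varphi$. Proposition~\ref{group}, applied at $\varphi$, shows that $\kappa(C'_j)\to\kappa(C')$. We put $\calU=\{u\mid C_u\in\calV_0\}$ and $\calV=\kappa^{-1}(\calU)$.

By Proposition~\ref{dictionary}(3), each $C'\in\calV$ is equivalent to $C_{\kappa(C')}$. By Propositions~\ref{dictionary}(4) and~\ref{group}(3), equivalent elements have the same image under $\kappa$. This proves (1).

Smooth paths are preserved by Propositions~\ref{dictionary}(2) and~\ref{group}(1). For a smooth path $C_t$ through $C$ we have $g_t^{-1}(\hol C_t)g_t=\rho_{\varphi(t)}$ with $g_t$ smooth and small. By Lemma~\ref{centralizer} the element $g_0$ is central, so we may take $g_0=1$. Reducing the identity modulo $t^2$ gives (2).

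There are only countably many homotopy classes of maps $C\to C$. Suppose that the foliations of $C_{u'}$ and $C_{u''}$ are mapped to that of $C_u$ by homotopic diffeomorphisms. Then they are related to each other by a diffeomorphism homotopic to the identity, so $u'=u''$ by Propositions~\ref{dictionary}(4) and~\ref{group}(3). This proves (3).
\end{proof}

\section{Applications}

If all unknowns are constants, Theorems~\ref{formal} and~\ref{smooth} show that the germ of any affine $\Q$-scheme of finite type at a real point is the moduli space of a coisotropic submanifold, in both senses. This is Murphy's law in the spirit of \cite{Va}. For example, the first obstruction can occur at any order. We now use nonconstant unknowns to separate the formal theory from the smooth one.

\subsection{Two equations on the circle}

Write $z=e^{ix}$, so that $\partial_z=-ie^{-ix}\partial_x$. The first equation is the one solved by Euler's divergent series. Its unknowns are a real constant $t$ and a function $v\in C^\infty(\T,\CC)$:
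\begin{equation}\label{euler}
v-t\,\partial_zv=z^{-1}.
\end{equation}

\begin{Lemma}\label{L1}
The only solution of \eqref{euler} is $(t,v)=(0,z^{-1})$. Its formal deformations over $A$ correspond bijectively to the elements $t\in\frm$.
\end{Lemma}

\begin{proof}
For $t\ne0$ the equation reads $\partial_z(e^{-z/t}v)=-e^{-z/t}/(tz)$. The contour integral over $|z|=1$ vanishes on the left but not on the right. For nilpotent $t$ the operator $1-t\partial_z$ is invertible.
\end{proof}

For $u\in C^\infty(\T,\CC)$ let $\hat u_m$ be the Fourier coefficients and put $\|u\|^2=\sum|\hat u_m|^2$. Let $K$ be convolution with the Poisson kernel $3/(5-4\cos x)$, normalized so that $Kz^m=2^{-|m|}z^m$. The second equation is
\begin{equation}\label{theta}
z\,Ku=\|u\|^2\,(u-\hat u_0).
\end{equation}
By Example~\ref{integrals} it can be written as a differential system on $\T^2$, in which the kernel is one more unknown, fixed by a polynomial equation. The base point $u=0$ is real-analytic, together with all auxiliary unknowns.

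\begin{Lemma}\label{L2}
The solution $u=0$ of \eqref{theta} has no nonzero formal deformations. The map $u\mapsto\hat u_0$ is a homeomorphism from the space of solutions onto $\CC$. There is a smooth path of solutions $u(t)$ with $u(0)=0$ whose mean values are real and strictly increasing for $t\ge0$.
\end{Lemma}

\begin{proof}
The linearized equation is $Ku=0$, and $K$ is injective. The first claim follows by induction on the powers of $\frm$.

Let $u\ne0$ and $\lambda=\|u\|^2$. The equation says that $\hat u_{-1}=0$ and that $2^{-|m|}\hat u_m=\lambda\hat u_{m+1}$ for $m\ne-1$. Equivalently, $\hat u_m=0$ for $m<0$ and
\[
\hat u_m=\lambda^{-m}2^{-m(m-1)/2}\,\hat u_0\qquad\text{for }m\ge0 .
\]
The condition $\lambda=\|u\|^2$ becomes
\[
|\hat u_0|^2=\lambda\Bigl(\sum_{m\ge0}\lambda^{-2m}2^{-m(m-1)}\Bigr)^{-1},
\]
and the right-hand side is an increasing homeomorphism of $(0,\infty)$ in the variable $\lambda$. So there is exactly one solution for each value of $\hat u_0$, and it depends continuously on $\hat u_0\ne0$.

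Write $\lambda=2^{-s}$. Up to a constant phase the solution is
\[
U_s=2^{-s/2}\,c(s)\sum_{m\ge0}2^{-(m-s-1/2)^2/2}z^m,\qquad c(s)=\Bigl(\sum_{m\ge0}2^{-(m-s-1/2)^2}\Bigr)^{-1/2}.
\]
For $s\ge1$ the function $c$ and each of its derivatives are bounded. Hence
\[
\|\partial_s^jU_s\|_{C^k}=O(s^k2^{-s/2})\qquad\text{as }s\to\infty,
\]
for all $j$ and $k$. This gives continuity at $\hat u_0=0$. It also shows that $u(t)=U_{1/t^2}$ extends smoothly by $0$ to $t=0$.
\end{proof}

\subsection{Formal and actual moduli}

\begin{Theorem}\label{independent}
Let $X\subset\mathbb A^a$ and $Y\subset\mathbb A^b$ be closed subschemes over $\Q$ containing the origin. There is a closed real-analytic coisotropic submanifold $C$ of a closed real-analytic symplectic manifold such that
\begin{itemize}
\item $\Def_C$ is pro-represented by the completed local ring of $X_\R$ at $0$;
\item the local moduli space of $C$ is homeomorphic to a neighbourhood of $0$ in $Y(\R)$.
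\end{itemize}
\end{Theorem}

\begin{proof}
Take $a$ copies $(t_j,v_j)$ of \eqref{euler} and $b$ copies $u_l$ of \eqref{theta}. Require that $(t_1,\dots,t_a)$ satisfy the equations of $X$, and that the mean values of the $u_l$ be real and satisfy the equations of $Y$. By Lemmas~\ref{L1} and~\ref{L2}, $\Sol(A)$ is the set of points of $X$ with coordinates in $\frm$, while $\Sol$ is homeomorphic to $Y(\R)$. Now apply Theorems~\ref{formal} and~\ref{smooth}.
\end{proof}

\begin{Corollary}\label{flexible}
There is a closed real-analytic coisotropic submanifold $C$ with $H^1(\calF)=0$ which is not rigid. In fact there is a smooth path $C_t$ of coisotropic submanifolds with $C_0=C$ such that, for every $\epsilon>0$, the characteristic foliations of the $C_t$ with $0<t<\epsilon$ fall into uncountably many diffeomorphism classes.
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{formal} and parts (2) and (3) of Theorem~\ref{smooth} to \eqref{theta} and the path of Lemma~\ref{L2}.
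\end{proof}

In particular this deformation is not trivialized by any symplectomorphisms of the ambient manifold, whether or not they are close to the identity.

\begin{Corollary}\label{rigid}
There is a rigid closed real-analytic coisotropic submanifold $C$ with $H^1(\calF)=\R$ and with $\Def_C$ pro-represented by $\R[[t]]$. Every class in $H^1(\calF)$ extends to a formal deformation of infinite order, but no nonzero class is tangent to a smooth path of coisotropic submanifolds.
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{formal} and parts (1) and (2) of Theorem~\ref{smooth} to \eqref{euler}.
\end{proof}

\begin{Remark}
The construction determines $H^1(\calF)$ and the functor $\Def_C$, but it gives no control of $H^2(\calF)$. It does not decide whether $H^2(\calF)=0$ implies that all first order deformations are tangent to smooth paths.
\end{Remark}

\subsection{Group actions and foliations}\label{s:actions}

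Now put
\[
S=\T^n\times\SU(N),\qquad\calG=\Diff(S),\qquad\frg=\Vect(S).
\]
The group $C^\infty(\T^n,\SU(N))$ acts on $S$ by left multiplication in the fibres, and $L\in\SL_n(\Z)$ acts by $\hat L=L\times\id$. Let $\Gamma_0=\SL_n(\Z)\times\Lambda\times\Lambda$, where the two copies of $\Lambda$ act by left and by right translations. We define $\Gamma$ and $\rho_\varphi$ as before, using the left copy of $\Lambda$ in the relations. The only change is that $\Theta$ in (R1) is replaced by a finite set of generators of the right copy.

\begin{Theorem}\label{actions}
Proposition~\ref{group} holds for these data. Thus every pointed differential system is, formally and smoothly, the deformation problem modulo conjugation of an action of a finitely presented group on a closed manifold. Moreover, Theorems~\ref{formal} and~\ref{smooth} hold for the foliation $\calF$ of $\tilde B\times_\Gamma S$ obtained by suspending this action, with equivalence given by isotopy through foliations transverse to the fibres, and with $H^1(\calF,N\calF)$ in place of $H^1(\calF)$.
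\end{Theorem}

\begin{proof}
We check the Lemmas used in Proposition~\ref{group}. A diffeomorphism commuting with $\Lambda\times\Lambda$ is the product of a diffeomorphism $\psi_0$ of $\T^n$ and of the translation by a central element of $\SU(N)$. If it commutes with $\Gamma_0$, then $\psi_0=\pm\id$ as before. Likewise $\frg^{\Lambda\times\Lambda}=\Vect(\T^n)$ and $\frg^{\Gamma_0}=0$. This replaces Lemma~\ref{centralizer}; note that central translations commute with all $\rho_\varphi$.

The smooth part of Lemma~\ref{frame} follows from the same two applications of Theorem~\ref{FM}, and no lifting is needed. In the formal part, the Sobolev argument gives $H^1(\Lambda\times\Lambda,\frg)=0$. Then $H^1(\Gamma_0,\frg)=H^1(\SL_n(\Z),\Vect(\T^n))$, which vanishes for $n\ge7$ by a theorem of Lewis \cite{Le}.

For Lemma~\ref{unknown}, a small deformation of $E(\varphi)$ which commutes with right translations has the form $(x,k)\mapsto(\chi(x),f(x)k)$. By (R3), $\chi^2=\id$. Since $\chi$ is small, $\chi=\id$. By (R1), $f=\diag(f_1,f_2,f_3,\dots,f_3)$. By (R3) again, $f_1f_2=1$ and $f_3^2=1$, so $f_3=1$. Relation (R4) and Lemma~\ref{equation} are unchanged. This proves Proposition~\ref{group}.

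Foliations near $\calF$ are transverse to the fibres, so they are flat connections with structure group $\calG$. The complex $\Omega(\tilde B,\frg)^\Gamma$ is the foliated de~Rham complex with values in $N\calF$, and paths of gauge transformations are fibre-preserving isotopies. Hence parts (1)--(4) of Proposition~\ref{dictionary}, and the deduction of the two Theorems from them, carry over with the same proofs.
\end{proof}

Applying this to \eqref{theta} we obtain the following.

\begin{Corollary}
There is a real-analytic action $\rho_0$ of a finitely presented group $\Gamma$ on a closed manifold $S$ with $H^1(\Gamma,\Vect(S))=0$ which lies on a smooth path $\rho_t$, $0\le t<\epsilon$, of actions that are pairwise nonconjugate in $\Diff(S)$. Likewise, there is a real-analytic foliation $\calF$ of a closed manifold with $H^1(\calF,N\calF)=0$ which lies on a smooth path of foliations meeting uncountably many diffeomorphism classes in every neighbourhood of $\calF$.
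\end{Corollary}

\begin{Remark}
So the tameness hypotheses in \cite{Fi,Ha} cannot be dropped. The source of the failure is that the operator $K$ in \eqref{theta} is injective but does not have closed range. For a foliation regarded as a Lie algebroid, the group $H^2_{\mathrm{def}}$ of \cite{CM} equals $H^1(\calF,N\calF)$. Hence a Lie algebroid over a closed manifold with $H^2_{\mathrm{def}}=0$ need not be rigid either.
\end{Remark}

\appendix

\section*{Appendix. Proof of Lemma~\ref{reduction}}

Let the differential system be given on $\T^d$ and put $n=\max(7,d+1)$. For $k\ne l$ let $L_{kl}\in\SL_n(\Z)$ replace $x_k$ by $x_k+x_l$. Each step below adds unknowns which are uniquely determined by the previous ones, in both settings. In particular we may use expressions $\varphi\circ L$ freely, since they can be named by means of \eqref{F1}.

\emph{Independence of a variable.} A continuous function satisfies $f\circ L_{kl}=f$ if and only if it is independent of $x_k$. Indeed, this is clear where $x_l/2\pi$ is irrational, and it follows everywhere by continuity.

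\emph{Coordinates.} Introduce circle-valued unknowns $\varphi_1,\dots,\varphi_n$, with base point $\varphi_k=e^{ix_k}$. Require that $\varphi_k$ depend only on $x_k$ and that $\varphi_k\circ L_{kl}=\varphi_k\varphi_l$ for $k\ne l$. A small deformation $\varphi_k=e^{i(x_k+a_k(x_k))}$ then satisfies
\[
a_k(x_k+x_l)=a_k(x_k)+a_l(x_l).
\]
Differentiating in $x_l$ shows that $a_k'$ is constant, hence zero by periodicity. The equation then gives $a_l=0$. So $\cos x_k$ and $\sin x_k$ are Laurent polynomials in the unknowns.

\emph{Real unknowns.} Replace a real unknown $f$ by $\varphi=(1+if)/(1-if)$, so that $f=i(1-\varphi)/(1+\varphi)$. This identifies small deformations of $f$ with small deformations of $\varphi$, and it commutes with composition with $L$. The function $1+\varphi$ is invertible near the base point. After clearing denominators, a polynomial equation over $\Q$ in real unknowns and in the $\cos x_k$, $\sin x_k$ therefore takes the form \eqref{F2}.

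\emph{Derivatives.} Let $f$ be a real unknown independent of $x_n$, and let $k\le d$. Add real unknowns $f_1$ and $f_2$, require $f_1$ to be independent of $x_n$, and impose
\[
f\circ L_{kn}-f=f_1\sin x_n+f_2\,(1-\cos x_n).
\]
Differentiating in $x_n$ at $x_n=0$ gives $f_1=\partial_kf$. The function $1-\cos x_n$ vanishes only at $x_n=0$, and exactly to second order. So by Taylor's formula there is a unique smooth $f_2$ solving the equation. It depends linearly and continuously on $f$, and it is real-analytic if $f$ is.

We now regard the components of $u$ as real unknowns on $\T^n$ which are independent of $x_{d+1},\dots,x_n$. We introduce, one after the other, all the derivatives occurring in the system, and impose the given polynomial equations. The result is a functional system. Near the base point its solutions are obtained from those of the differential system by continuous linear operators and the substitution $f\mapsto\varphi$, and $u$ is recovered by the inverse substitution. The same formulas apply over a test algebra, so they define an equivalence. They also preserve real-analyticity. \qed

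\end{document}
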